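# Global large solutions of the one-dimensional Navier–Stokes–Fourier and planar MHD equations with hard-sphere transport coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a gas of hard spheres, kinetic theory gives viscosities and a heat conductivity proportional to $\sqrt\theta$. With these coefficients, we prove that the one-dimensional compressible Navier–Stokes and planar MHD equations on an interval have a unique global strong solution for arbitrary $H^1$ data with positive density and temperature. The solution converges exponentially to equilibrium. The adiabatic exponent and the Prandtl number are arbitrary. The main tool is a two-point interaction functional, summed over dyadic scales around a fluid particle, which replaces the Kazhikhov–Shelukhin representation of the density.

## 1. Introduction

In the Lagrangian mass coordinate $x\in(0,1)$, the planar MHD equations of an ideal polytropic gas are

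$$
\begin{aligned}
&v_t=u_x,\qquad u_t+\big(p+\tfrac12|b|^2\big)_x=\Big(\frac{\mu u_x}{v}\Big)_x,\qquad p=\frac{R\theta}{v},\\
&w_t-b_x=\Big(\frac{\lambda w_x}{v}\Big)_x,\qquad (vb)_t-w_x=\Big(\frac{\nu b_x}{v}\Big)_x,\\
&c_v\theta_t+pu_x=\Big(\frac{\kappa\theta_x}{v}\Big)_x+\frac{\mu u_x^2+\lambda|w_x|^2+\nu|b_x|^2}{v},\\
&(u,w,b,\theta_x)|_{x=0,1}=0 .
\end{aligned}\tag{1.1}
$$

Here $v$ is the specific volume, $u$ the longitudinal velocity and $\theta$ the temperature. The transverse velocity $w$ and the magnetic field $b$ take values in $\mathbb R^2$, and $R,c_v,\nu$ are positive constants. For $w=b=0$ this is the Navier–Stokes–Fourier system.

The Chapman–Enskog expansion [3] gives $\mu,\lambda\propto\theta^\alpha$ and $\kappa\propto\theta^\beta$ with $\alpha=\beta\ge\frac12$. The value $\frac12$ corresponds to hard spheres. Global solvability for large data under such laws has been a long-standing problem, even without a magnetic field [7, 11, 16].

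### Previous results

*Constant viscosity.* Kazhikhov and Shelukhin [8] treated constant coefficients. Jenssen and Karper [7], Pan and Zhang [13], and Huang and Shi [5] allowed $\kappa\propto\theta^\beta$. Huang, Shi and Sun [6] proved uniform bounds and exponential stability for (1.1) with constant viscosities and $\beta\ge0$. They singled out temperature-dependent viscosity as the main difficulty of the physical model.

*Temperature-dependent viscosity.* To my knowledge, all previous global results for strong solutions need a small or a large parameter.

- Liu, Yang, Zhao and Zou [11] assume that the adiabatic exponent is close to $1$, depending on the data.
- Wang and Zhao [17], Sun, Zhang and Zhao [15], and Wang and Zhang [16] assume that $\alpha$ is small, depending on the data. The same holds for the MHD results of Li and Liu [9] and the earlier ones surveyed there.
- Li, Lu and Shang [10] allow vacuum. They assume $\alpha>2$, $\beta>2\alpha+4$, and a boundary temperature that is large compared with the data.

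### The new result

We assume that $\mu,\lambda,\kappa\in C^2(0,\infty)$ are functions of $\theta$ and that, for some $K\geq 1$ and $\alpha<2$,

$$
K^{-1}\sqrt\theta\le\mu\le K(1+\theta)^\alpha,\qquad K^{-1}\mu\le\lambda,\kappa\le K\mu,\qquad \theta|\mu'|+\theta^2|\mu''|\le K\mu. \tag{H}
$$

Write $V=(u,w,b,\theta)$. A *strong solution* on $[0,T)$ has $v,\theta>0$ on $[0,1]\times[0,T)$ and, for every $\tau<T$,
$$v\in H^1(0,\tau;H^1),\qquad V\in X_\tau:=H^1(0,\tau;L^2)\cap L^2(0,\tau;H^2)\cap C([0,\tau];H^1).$$

**Theorem 1.** *Assume (H). Let $v_0,\theta_0\in H^1(0,1)$ have positive infima, and let $u_0,w_0,b_0\in H^1_0(0,1)$. Then (1.1) has a unique global strong solution with these data. There are $C,c>0$, depending on the coefficients and the data, such that for all $t\ge0$*
$$C^{-1}\le v,\theta\le C,\qquad \|(v-\bar v,u,w,b,\theta-\bar\theta)(t)\|_{H^1}\le Ce^{-ct},$$
*where*
$$\bar v=\int_0^1v_0\,dx,\qquad \bar\theta=\int_0^1\Big(\theta_0+\frac{u_0^2+|w_0|^2+v_0|b_0|^2}{2c_v}\Big)dx.$$

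Hypothesis (H) includes the exact hard-sphere law $(\mu,\lambda,\kappa)=(\tilde\mu,\tilde\lambda,\tilde\kappa)\sqrt\theta$, with arbitrary positive constants. It also includes coefficients proportional to $1+\theta^\alpha$ or $\sqrt\theta+\theta^\alpha$ for $\frac12\le\alpha<2$. For larger pure powers, including Maxwell molecules ($\alpha=1$), it leaves only one possible mode of breakdown.

**Corollary 2.** *Let $\mu,\lambda,\kappa$ be positive multiples of $\theta^\alpha$, with $\frac12<\alpha<2$. If $\inf\theta>0$ on the maximal interval of existence, then the solution is global and the conclusions of Theorem 1 hold.*

To see this, modify the coefficients below $\frac12\inf\theta$ so that (H) holds, and use uniqueness.

I do not prove that $\inf\theta>0$ for these larger powers. Also, the proof does not show that the constants in Theorem 1 depend only on norms and lower bounds of the data.

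### Idea of the proof

Let $\sigma=\mu u_x/v-p$. The density of a particle is governed by $\int\sigma/\mu\,dt$. For constant $\mu$, conservation of momentum controls this integral [8]. For variable $\mu$ the form $du/\mu(\theta)$ is not closed, so no function of $(u,\theta)$ has flux $\sigma/\mu$.

A bounded function of *two* states can have this flux, up to an error that vanishes when the states agree. We sum such interactions over dyadic neighbourhoods of the particle in physical space. When $\mu\gtrsim\sqrt\theta$, the entropy production controls the errors up to a logarithmic weight, without any pointwise bound on $v$ or $\theta$. This puts $v^{\pm1}$ in every $L^r$ (Sections 3 and 4). Sections 5 and 6 remove the logarithm, Section 7 bounds the temperature, and Section 8 proves decay.

The two-point functional is in the spirit of those of Glimm [4] and Bony [1]. We also use an exponential integrability argument of Brezis and Merle [2] and two ideas of Nash [12].

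## 2. Preliminaries

### Local theory

Local existence is standard, and we recall the argument. Put $v=v_0+\int_0^tu_x\,ds$. The system becomes $V_t-\mathsf a(v,\theta)V_{xx}=\mathsf f$, with $\mathsf a$ positive and diagonal. The right side is a combination of $v_x$, $V_x$, $v_xV_x$ and $V_x\otimes V_x$, with $C^1$ coefficients depending on $(v,V)$.

Freeze $\mathsf a$ at $t=0$. Testing the resulting linear problem with $V_{xx}$ bounds its solution in $X_\tau$ by the $H^1$ norm of the data and the $L^2$ norm of the right side. Moreover,
$$\|V-V(0)\|_{L^\infty_{t,x}}+\|V_x\|_{L^2_tL^\infty_x}+\|v-v_0\|_{L^\infty_tH^1_x}\le C\tau^{1/4}\|V\|_{X_\tau}\qquad(\tau\le1).$$
The contraction principle therefore gives a unique local strong solution. Its lifespan is bounded below in terms of the $H^1$ norm of the data and the infima of $v_0,\theta_0$.

Fix the maximal solution, on $[0,T)$ with $T\le\infty$. It suffices to prove the estimates of Theorem 1 on $[0,T)$. Constants $C,c>0$ may depend on this solution, but not on the times or points under consideration.

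### Notation

Rescale $\theta$ so that $R=1$. Extend $v,\theta$ evenly and $u,w,b$ oddly to $2$-periodic functions, and let $\mathbb T=\mathbb R/2\mathbb Z$. The Eulerian position is $y(x,t)=\int_0^xv\,dx'$, so that
$$y_t=u,\qquad dy=v\,dx,\qquad f_y=f_x/v.$$
The length $L=\int_{\mathbb T}v\,dx$ of a period is constant. Unless stated otherwise, time derivatives are taken at fixed $x$.

We write $\|\cdot\|_r$ for the norm of $L^r(\mathbb T,dx)$ and $\|\cdot\|_*$ for that of $L^2(\mathbb T,dy)$. A function of time is in $L^r_{\rm ul}$ if its $L^r$ norms on the intervals $(\tau,\tau+1)\cap(0,T)$ are uniformly bounded.

Set
$$\rho=\frac1v,\quad \mathbf u=(u,w),\quad \sigma=\mu u_y-p,\quad q=\kappa\theta_y,\quad g=\frac\theta\mu,\quad z=\frac\sigma\mu=u_y-\rho g .$$
With $\varsigma=\operatorname{sgn}\sin\pi x$, the extended functions satisfy

$$
\begin{aligned}
&u_t=\sigma_x-b\cdot b_x,\qquad w_t=(\lambda w_y+\varsigma b)_x,\qquad (vb)_t=(\nu b_y+\varsigma w)_x,\\
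&c_v\theta_t=q_x+v\big(\sigma u_y+\lambda|w_y|^2+\nu|b_y|^2\big).
\end{aligned}\tag{2.1}
$$

Since $b,w$ vanish at the integers, $(\varsigma b)_x=\varsigma b_x$ and $(\varsigma w)_x=\varsigma w_x$.

The mass equation reads $v_t=zv+g$. With $Z(x;\tau,t)=\int_\tau^tz(x,s)\,ds$, it gives

$$v(x,t)=e^{Z(x;\tau,t)}v(x,\tau)+\int_\tau^te^{Z(x;s,t)}g(x,s)\,ds. \tag{2.2}$$

### Energy and entropy

Define $j,k\ge0$ and $D,N$ by
$$j^2=\frac{\mu u_y^2+\lambda|w_y|^2+\nu|b_y|^2}{\theta}+\frac{\kappa\theta_y^2}{\theta^2},\qquad k=\rho\sqrt g,$$
$$D(t)=\|j\|_*^2,\qquad N(t)=\|k\|_*^2=\int\rho g\,dx.$$
The energy $\int\big(c_v\theta+\frac12|\mathbf u|^2+\frac12v|b|^2\big)dx$ is conserved, and $\frac{d}{dt}\int(c_v\ln\theta+\ln v)\,dx=D$. Hence

$$\int\big(\theta+|\mathbf u|^2+v|b|^2+|\ln\theta|+|\ln v|\big)dx+\int_0^TD\,dt\le C. \tag{2.3}$$

By (H), $g\le K\sqrt\theta$ and $|\ln g|\le C(1+|\ln\theta|)$. Together with Jensen's inequality, this shows that $\int\theta\,dx$ and $\int g\,dx$ lie between positive constants. So there is $c_0>0$ with

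$$-C\le\bar z(t):=\frac1L\int z\,dy=-\frac1L\int g\,dx\le-2c_0. \tag{2.4}$$

The definitions and (H) give

$$\frac{|u_y|}{\sqrt\theta}+\frac{|\theta_y|}{\theta}\le\frac{Cj}{\sqrt\mu},\qquad \frac{|\sigma|}{\sqrt\theta}+\frac{|q|}{\theta}\le C\sqrt\mu\,(j+k), \tag{2.5}$$

$$|u_y|\le\sqrt g\,j,\qquad |(\sqrt g)_y|+|(\theta^{1/4})_y|\le Cj. \tag{2.6}$$

The last inequality uses $\mu\ge K^{-1}\sqrt\theta$. It shows that the oscillation of $\theta^{1/4}$ is at most $C\sqrt D$. Consequently

$$\|g\|_\infty+\|\theta\|_\infty^{1/2}\le C(1+D),\qquad \|b\|_*^2\le CD. \tag{2.7}$$

For the bound on $b$, use (2.3) if $D>1$. If $D\le1$, use $|b_y|\le Cj$ and $b(0,t)=0$.

Call a time *good* if $D(t)\le d_0$, where $d_0>0$ is so small that $c\le\theta(\cdot,t)\le C$ at such times (compare [9]). The other times form a set of finite measure. Thus there is $t_1$ such that every subinterval of $[0,T)$ of length $t_1$ contains a set of good times of measure $1$.

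## 3. A dyadic decomposition around a particle

Fix $x_0$. For $x\in\mathbb R$ and $n\ge0$, put
$$Y=y(x,t)-y(x_0,t),\qquad \ell_n=2^{-n}L,\qquad B_n=\{|Y|\le2\ell_n\},$$
$$\omega_n=\min\{1,(2-|Y|/\ell_n)_+\},\qquad M_n=\int\omega_n\,dx,\qquad \langle f\rangle_n=\frac1{M_n}\int\omega_nf\,dx .$$
Integrals containing these compactly supported weights are taken over $\mathbb R$. The set $B_0$ consists of four periods, so $M_0\le8$.

Let $\chi=1_{\{x>x_0\}}$ and $\chi_n=\langle\chi\rangle_n$, and define
$$\psi_n=\omega_n(\chi-\chi_n)-\omega_{n+1}(\chi-\chi_{n+1}),\qquad \epsilon_n=1-\frac{M_{n+1}}{M_n},$$
$$\mathcal L(x)=1+\ln\frac1{\operatorname{dist}(x,2\mathbb Z)}.$$
Note that $\sum\epsilon_nM_n\le8$. Let $\mathcal Mf$ denote the uncentred Hardy–Littlewood maximal function of $f1_{B_0}$ in the variable $y$.

**Lemma 3.** *The following hold with absolute constants. The functions $f,f_1,f_2\ge0$ are periodic.*

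(a) *$\psi_n$ is locally Lipschitz in $(x,t)$, is supported in $B_n$, and satisfies $\int\psi_n\,dx=0$. Moreover,*
$$\int|\psi_n|\,dx\le2\epsilon_nM_n,\qquad \int|\partial_t\psi_n|\,dx\le2\int\big(|\partial_t\omega_n|+|\partial_t\omega_{n+1}|\big)dx.$$

(b) $\displaystyle Z(x_0;\tau,t)-\int_\tau^t\bar z\,ds=\sum_n\int_\tau^t\!\!\int z\,\partial_y\psi_n\,dy\,ds.$

(c) $\displaystyle \sum_n\int\big(|\partial_y\psi_n|+|\partial_y\omega_n|\big)f_1\,dy\int_{B_n}f_2\,dy\le C\|f_1\|_*\|f_2\|_*.$

(d) $\displaystyle \sum_n|\partial_t\omega_n|\le2\,\frac{|u(x,t)-u(x_0,t)|}{|Y|}\,1_{B_0}.$

(e) $\displaystyle \sum_n\int\big(|\psi_n|+\epsilon_n\omega_n\big)f\,dy\le C\int_{\mathbb T}\mathcal L(x-x_0)f\,dy.$

*Proof.* (a) The integral of $\psi_n$ vanishes by definition. Write
$$\psi_n=(\omega_n-\omega_{n+1})(\chi-\chi_{n+1})+(\chi_{n+1}-\chi_n)\omega_n .$$
This has no jump, since $\omega_n=\omega_{n+1}$ near $x_0$. Integrating it gives $|\chi_{n+1}-\chi_n|\le\epsilon_n$. Hence
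$$|\psi_n|\le\omega_n-\omega_{n+1}+\epsilon_n\omega_n, \tag{3.1}$$
which gives the first bound. The second follows from $M_n\chi_n'=\int(\chi-\chi_n)\partial_t\omega_n\,dx$.

(b) Let $z_n^\pm$ be the $dy$-average of $z$ over $\{\ell_n<\pm Y<2\ell_n\}$, and put $z_n=(1-\chi_n)z_n^++\chi_nz_n^-$. Then $\int z\,\partial_y\psi_n\,dy=z_{n+1}-z_n$. We have $z_0=\bar z$. Since $z\in L^2(\tau,t;H^1)$, we also have $z_n\to z(x_0,\cdot)$ in $L^1(\tau,t)$.

(c) The derivatives are bounded by $C/\ell_n$ and supported in the sets $\{\ell_n/2\le|Y|\le2\ell_n\}$, which have bounded overlap. On $B_n$ we have $\ell_n^{-1}\int_{B_n}f_2\,dy\le4\mathcal Mf_2$. So the sum is at most $C\int_{B_0}f_1\,\mathcal Mf_2\,dy$, and the maximal theorem applies.

(d) The function $|\partial_t\omega_n|$ equals $|Y_t|/\ell_n$ on $\{\ell_n<|Y|<2\ell_n\}$ and vanishes elsewhere. These sets are disjoint.

(e) For $x\ne x_0$ in the interior of $B_0$, let $m$ be the largest index with $\omega_m(x)>0$. If $m\ge1$, then $\omega_{m-1}=1$ between $x_0$ and $x$, so $M_{m-1}\ge|x-x_0|$. Since $\epsilon_n\le\min\{1,\ln(M_n/M_{n+1})\}$,
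$$\sum_n\epsilon_n\omega_n(x)\le2+\ln\frac8{|x-x_0|}.$$
This also holds if $m=0$. Now use (3.1) and periodicity. ∎

## 4. The interaction estimate

Put $\mathcal R=j^2+|b|^2+jk$. By (2.7), $\int\mathcal R\,dy\le C(D+\sqrt{DN})$.

**Proposition 4.** *For all $x_0$ and $0\le\tau\le t<T$,*
$$\Big|Z(x_0;\tau,t)-\int_\tau^t\bar z\,ds\Big|\le C+C\int_\tau^t\sqrt{DN}\,ds+C\int_\tau^t\!\!\int_{\mathbb T}\mathcal L(x-x_0)\,\mathcal R\,dy\,ds. \tag{4.1}$$

*Proof.* **Step 1: a function of two states.** Fix $\Phi\in C_c^\infty(\mathbb R^2)$ with $\Phi(\xi,\eta)=\xi$ near the origin. For states $U=(u,\theta)$ and $U'=(u',\theta')$, set
$$\xi=\frac{u-u'}{\sqrt\theta},\qquad \eta=\ln\frac\theta{\theta'},\qquad m(\theta)=\frac{\sqrt\theta}{\mu(\theta)},$$
$$\Gamma(U,U')=m(\theta)\,\Phi(\xi,\eta),\qquad d(U,U')=\min\{1,|\xi|+|\eta|\}.$$
Note that $d(U,U')\le C\,d(U',U)$.

By (H), the function $m$ and its first two derivatives with respect to $\ln\theta$ are bounded. Also $\theta$ and $\theta'$ are comparable on the support of $\Gamma$. Thus
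$$\theta^{i/2+l}\,|\partial_u^i\partial_\theta^l\Gamma|+(\theta')^{i/2+l}\,|\partial_{u'}^i\partial_{\theta'}^l\Gamma|\le C\qquad(i+l\le2). \tag{4.2}$$
Since $\Phi(0)=0$ and $\nabla\Phi(0)=(1,0)$, we also have
$$\big|\sqrt\theta\,\Gamma_u-m(\theta)\big|+\big|\sqrt{\theta'}\,\Gamma_{u'}+m(\theta')\big|+|\theta\Gamma_\theta|+|\theta'\Gamma_{\theta'}|\le C\,d(U,U'). \tag{4.3}$$

**Step 2: the distance between states.** Let $U=U(x,t)$ and $U'=U(x',t)$, with $x,x'\in B_n$. We claim that
$$\big(\sqrt{\mu(\theta)}+\sqrt{\mu(\theta')}\big)\,d(U,U')\le C\int_{B_n}j\,dy. \tag{4.4}$$
Move from $x$ towards $x'$. Stop at the first point $x''$ where $d(U,U(x''))=1$, or at $x''=x'$ if there is no such point. Along the way the temperature is comparable to $\theta(x)$, so by (H) the viscosity is comparable to $\mu(\theta(x))$. Integrating the first inequality in (2.5) gives
$$d(U,U')\le d(U,U(x''))\le C\mu(\theta(x))^{-1/2}\int_{B_n}j\,dy.$$
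Exchanging $x$ and $x'$ proves (4.4).

**Step 3: a balance law.** By (2.1) and the chain rule,
$$\partial_t\Gamma(U,U')=\partial_xF+\partial_{x'}F'+v(x)\Sigma+v(x')\Sigma',$$
where $F=\Gamma_u\sigma(x)+c_v^{-1}\Gamma_\theta q(x)$ and
$$\Sigma=-(\Gamma_u)_y\,\sigma-c_v^{-1}(\Gamma_\theta)_y\,q-\Gamma_u\,b\cdot b_y+c_v^{-1}\Gamma_\theta\big(\sigma u_y+\lambda|w_y|^2+\nu|b_y|^2\big).$$
The terms $F'$ and $\Sigma'$ are the same expressions in the primed variables.

By (2.5) and (4.2), $|\Sigma|\le Cj(j+k+|b|)\le C\mathcal R(x)$. Likewise $|\Sigma'|\le C\mathcal R(x')$.

Since $m\sigma/\sqrt\theta=z$, estimates (2.5), (4.3) and (4.4) give, for $x,x'\in B_n$,
$$|F-z(x)|\le C(j+k)(x)\int_{B_n}j\,dy,\qquad |F'+z(x')|\le C(j+k)(x')\int_{B_n}j\,dy. \tag{4.5}$$

**Step 4: the functional.** Define
$$Q_n(t)=\frac1{M_n}\iint\psi_n(x,t)\,\omega_n(x',t)\,\Gamma\big(U(x,t),U(x',t)\big)\,dx\,dx'.$$
By Lemma 3(a), $\sum|Q_n|\le C$.

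Differentiate $Q_n$ and integrate the fluxes by parts. The leading part $z(x)$ of $F$ contributes $-\int z\,\partial_y\psi_n\,dy$. The leading part $-z(x')$ of $F'$ contributes nothing, because $\int\psi_n\,dx=0$. By (4.5) and Lemma 3(a),

$$
\begin{aligned}
\Big|\frac{dQ_n}{dt}+\int z\,\partial_y\psi_n\,dy\Big|\le{}&C\int\big(|\partial_y\psi_n|+|\partial_y\omega_n|\big)(j+k)\,dy\int_{B_n}j\,dy\\
&+C\int\big(|\psi_n|+\epsilon_n\omega_n\big)\mathcal R\,dy+C\int\big(|\partial_t\omega_n|+|\partial_t\omega_{n+1}|\big)dx .
\end{aligned}
$$

Sum over $n$. The first terms add up to at most $C(D+\sqrt{DN})$ by Lemma 3(c). The second terms are handled by Lemma 3(e).

For the third terms, let $I$ be the interval between $x_0$ and $x\in B_0$. By (2.6),
$$|u(x)-u(x_0)|\le\sqrt{g(x)}\int_Ij\,dy+C\Big(\int_Ij\,dy\Big)^2\le C|Y|\big(\sqrt g\,\mathcal Mj+D\big)(x).$$
Since $\sqrt g\,dx=k\,dy$, Lemma 3(d) gives
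$$\sum_n\int|\partial_t\omega_n|\,dx\le C\int_{B_0}k\,\mathcal Mj\,dy+CD\le C(D+\sqrt{DN}).$$
Integrate in time, and use Lemma 3(b) and (2.3). ∎

**Proposition 5.** *For every $r<\infty$, $\ \sup_{t<T}\big(\|v\|_r+\|\rho\|_r\big)<\infty$.*

*Proof.* Since $z=(\ln v)_t-\rho g$,
$$\int_{\mathbb T}Z(x_0;\tau,t)\,dx_0=\Big[\int\ln v\,dx\Big]_\tau^t-\int_\tau^tN\,ds.$$
Integrate (4.1) in $x_0$ and use (2.3) and (2.4). This gives $\int_\tau^tN\le C(1+t-\tau)+C(\int_\tau^tN)^{1/2}$. Hence
$$\int_\tau^tN\,ds\le C(1+t-\tau). \tag{4.6}$$

If $\pi$ is a nonnegative measure on $\mathbb T$ of mass at most $\frac12$, then Jensen's inequality gives, as in [2],
$$\int_{\mathbb T}e^{\mathcal L*\pi}\,dx\le\int_{\mathbb T}e^{\mathcal L/2}\,dx<\infty. \tag{4.7}$$
Given $r$, choose $t_0<T$ so that $\int_{t_0}^TD\,dt$ is sufficiently small. On $[0,t_0]$ both $v$ and $\rho$ are bounded.

*The density.* For $t_0\le\tau\le t\le\tau+t_1$, the mass $\int_\tau^t\int\mathcal R\,dy\,ds$ is as small as we wish, by (4.6). So (4.1) and (4.7) give $\|e^{-Z(\cdot;\tau,t)}\|_r\le C$.

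If $t\le t_0+t_1$, then $\rho(t)\le\rho(t_0)e^{-Z(\cdot;t_0,t)}$ by (2.2). Otherwise, take a set $E\subset[t-t_1,t]$ of good times of measure $1$. By (2.2), $v(t)\ge c\int_Ee^{Z(\cdot;s,t)}ds$, and Jensen's inequality gives $\rho(t)\le C\int_Ee^{-Z(\cdot;s,t)}ds$. In both cases $\|\rho(t)\|_r\le C$.

*The volume.* We now have $\|\rho g\|_{3/2}\le\|\rho\|_6\|g\|_2\le C$. Hence $N+\int\mathcal L(x-x_0)^2k^2\,dy\le C$. The terms of (4.1) containing $N$ or $k$ are therefore at most $C\int_\tau^t\sqrt D\,ds\le C\sqrt{t-\tau}$. By (2.4), for $t_0\le\tau\le t$,
$$Z(x_0;\tau,t)\le C-c_0(t-\tau)+P(x_0),$$
where
$$P(x_0)=C\int_{t_0}^T\!\!\int\mathcal L(x-x_0)(j^2+|b|^2)\,dy\,ds .$$
By (2.7) and (4.7), $e^P\in L^r$. Finally, (2.2) and $g\le C(1+D)$ give $v\le Ce^P$ for $t\geq t_0$. ∎

## 5. Consequences for the other unknowns

For a positive continuous function $a$ on $\mathbb T\times[0,T)$, let $S(t,s)$ be the solution operator of $f_t=(af_x)_x$. It preserves positivity, constants and integrals.

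An *adjoint density ending at $t$* is a solution of $G_s=-(aG_x)_x$ for $s<t$ whose terminal value is smooth, positive and of integral $1$. A bound on $\int G(t)f\,dx$ for all such $G$ is a bound on $\sup f$.

**Lemma 6.** *Suppose $\sup_t\|1/a\|_5<\infty$. Then*
$$\|f\|_\infty^2\le C\|f\|_2^{8/9}\Big(\|f\|_2^2+\int af_x^2\,dx\Big)^{5/9}, \tag{5.1}$$
*and $\|S(t,s)\|_{L^1\to L^\infty}\le C(t-s)^{-5/9}$ for $0<t-s\le1$. If $a\ge c$, the exponent $5/9$ in the latter bound can be replaced by $1/2$.*

*Suppose also that $f\in X_\tau$ for all $\tau<T$, and that*
$$f_t\le(af_x+F)_x+F_0,\qquad \sup_t\|f\|_1<\infty,\qquad \|F^2/a\|_1+\|F_0\|_1\in L^{5/2}_{\rm ul}.$$
*Then $f$ is bounded above on $\mathbb T\times[0,T)$.*

*Proof.* Inequality (5.1) follows from $\|f\|_\infty\le C\|f\|_2^{4/9}\|f\|_{W^{1,5/3}}^{5/9}$ and $\|f_x\|_{5/3}^2\le\|1/a\|_5\int af_x^2$.

For the smoothing bound we follow Nash [12]. Take a homogeneous solution with $\|f\|_1\le1$, and put $E=\|f\|_2^2\le\|f\|_\infty$. Then (5.1) gives $E^{14/5}\le C(E-E')$, so $E(t)\le C(t-s)^{-5/9}$. The adjoint obeys the same bound, and composing the two gives the claim. If $a\ge c$, use $\|f\|_\infty^2\le C\|f\|_2\|f\|_{H^1}$ instead of (5.1).

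For the last assertion, test the inequality with an adjoint density on $[(t-1)_+,t]$. The initial term is bounded, using $\|f(0)\|_\infty$ if $t\le1$ and $\|f(t-1)\|_1$ otherwise. On $[t-2h,t-h]$, both $\sup G$ and $\iint aG_x^2$ are at most $Ch^{-5/9}$. So $F_0$ contributes at most $Ch^{3/5-5/9}$ there, and $F$ at most $Ch^{(3/5-5/9)/2}$. These bounds are summable over dyadic $h$. ∎

From now on, unless stated otherwise, $a=\kappa\rho/c_v$. The velocity equations take the form
$$\mathbf u_t=(\mathsf A\mathbf u_x+\mathbf F)_x,\qquad \mathsf A=\rho\operatorname{diag}(\mu,\lambda,\lambda),\qquad \mathbf F=\big(-p-\tfrac12|b|^2,\ \varsigma b\big). \tag{5.2}$$
The diagonal entries of $\mathsf A$ are comparable to $a$.

**Proposition 7.** *We have $\theta\ge c$, $\ |\mathbf u|+|b|\le C$ and $\int e^{c\theta}dx\le C$. Moreover,*
$$\int e^{c\theta}\big(\theta_y^2+|\mathbf u_y|^2\big)dy+\int|b_y|^5\,dy\in L^1_{\rm ul}. \tag{5.3}$$

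*Proof.* **Lower bound for $\theta$.** Since $v\sigma u_y\ge-\rho\theta^2/(4\mu)$,
$$\theta_t\ge(a\theta_x)_x-C\rho\theta^{3/2}. \tag{5.4}$$
By convexity, $f=\theta^{-1/2}$ satisfies $f_t\le(af_x)_x+C\rho$. So $\frac d{dt}\|f\|_{10}\le C$ by Proposition 5. As $f$ is bounded initially and at good times, $\|f\|_{10}\le C$ at all times. Then $1/a\le Cvf$ is bounded in $L^5$, and Lemma 6 gives $f\le C$.

**Bound for $b$.** In the Eulerian variables $(y,t)\in(\mathbb R/L\mathbb Z)\times[0,T)$,
$$\partial_tb|_{y}-\nu b_{yy}=(\varsigma w-ub)_y. \tag{5.5}$$
We have $\int|\mathbf u|^{3/2}dy\le\|\mathbf u\|_2^{3/2}\|v\|_4\le C$. The operator $\partial_ye^{\nu s\partial_y^2}$ maps $L^{3/2}$ to $L^\infty$ with norm at most $Cs^{-5/6}$. For $h\le\min\{1,t\}$, Duhamel's formula on $[t-h,t]$ and (2.3) give
$$\|b(t)\|_\infty\le Ch^{-1/4}+Ch^{1/6}\Big(1+\sup_{s\le t}\|b(s)\|_\infty\Big).$$
Fixing $h$ small yields $|b|\le C$.

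**Bound for $\mathbf u$.** By Hölder's inequality, $\int\rho\theta^{13/14}dx\le C$. Multiply (5.4) by $\theta^{-1/14}$, and use $\kappa\ge c\sqrt\theta$ and (2.7):
$$c\,\|(\theta^{5/7})_y\|_*^2\le\frac d{dt}\int\theta^{13/14}dx+C\int\rho\theta^{10/7}dx\le\frac d{dt}\int\theta^{13/14}dx+C(1+D).$$
Hence $\|\theta\|_\infty^{10/7}\in L^1_{\rm ul}$, and
$$\int\frac{(1+p)^2}{a}\,dx\le C+C\int\rho\theta^{3/2}dx\le C+C\|\theta\|_\infty^{4/7}\in L^{5/2}_{\rm ul}. \tag{5.6}$$
Apply Lemma 6 to each component of $\pm\mathbf u$ in (5.2). This gives $|\mathbf u|\le C$.

Now $\varsigma w-ub$ is bounded. The standard $L^5$ estimate for the heat equation with a right side in divergence form, applied to (5.5), gives $\int|b_y|^5dy\in L^1_{\rm ul}$. Near $t=0$ this bound follows from $b\in X_\tau$.

**Exponential moment.** Put
$$W=c_v\theta+|\mathbf u|^2,\qquad H=\frac{(1+p)^2}a+v|b_y|^2.$$
By (5.6) and the bound on $b_y$, we have $\|H\|_1\in L^{5/2}_{\rm ul}$. The function $W$ contains twice the kinetic energy, so the viscous heating appears in its equation with a negative sign. Precisely, (2.1) and (5.2) give
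$$W_t\le(aW_x+\Pi)_x-ca|\mathbf u_x|^2+CH,$$
where $\Pi=2\mathbf u\cdot(\mathsf A\mathbf u_x-a\mathbf u_x+\mathbf F)$ satisfies $\Pi^2/a\le C(a|\mathbf u_x|^2+H)$.

Let $\phi=e^{\varepsilon W/2}$, with $\varepsilon>0$ small and fixed. Testing with $\phi^2$ gives
$$\frac d{dt}\|\phi\|_2^2+c\int a\phi^2\big(W_x^2+|\mathbf u_x|^2\big)dx\le C\|H\|_1\|\phi\|_\infty^2 .$$
By (5.1) and Young's inequality, the right side is at most half of the dissipation term plus $C(1+\|H\|_1^{9/4})\|\phi\|_2^2$. Since $\phi$ is bounded initially and at good times, Gronwall's inequality gives $\|\phi\|_2\le C$. Integration over unit time intervals completes the proof of (5.3). ∎

## 6. Pointwise bounds for the volume

The logarithm in (4.1) came from the source terms $\Sigma,\Sigma'$. With Proposition 7 available, we can avoid it by averaging momentum and energy.

**Proposition 8.** *We have $c\le v\le C$. For all $x_0$ and $\tau\le t<T$,*
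$$-C(1+t-\tau)\le Z(x_0;\tau,t)\le C-c_0(t-\tau). \tag{6.1}$$

*Proof.* Let $\mathcal E=c_v\theta+\frac12|\mathbf u|^2$, $\ \mathbf s=(\sigma,\lambda w_y)$ and $\mathcal J=|\mathbf s|+|q|$. Since $\mathbf u$ and $b$ are bounded,
$$\mathbf u_t=\mathbf s_x+v\,O(|b_y|),\qquad \mathcal E_t=(q+\mathbf u\cdot\mathbf s)_x+v\,O(1+|b_y|^2). \tag{6.2}$$
Define
$$\theta_n=\frac1{c_v}\Big(\langle\mathcal E\rangle_n-\frac12|\langle\mathbf u\rangle_n|^2\Big),\qquad \tilde Q_n=\frac1{\mu(\theta_n)}\int\psi_nu\,dx,\qquad o_n=\int_{B_n}|V_y|\,dy.$$
Then $\theta_n\ge\inf\theta$, and $|\theta_n-\theta|\le Co_n$ on $B_n$. On $[\inf\theta,\infty)$ the function $1/\mu$ is bounded, and $|(1/\mu)'(s)|\le C/s$. By Lemma 3(a),
$$\Big|\int\psi_nu\,dx\Big|\le C\epsilon_nM_n\min\{1,o_n\},\qquad \sum_n|\tilde Q_n|\le C.$$
From (6.2),
$$M_n\Big|\frac{d\theta_n}{dt}\Big|\le C\int|\partial_y\omega_n|\,\mathcal J\,dy+C(1+\|b_y\|_*^2)+C\int|\partial_t\omega_n|(\theta+\theta_n)\,dx.$$
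Differentiating $\tilde Q_n$ and combining these estimates, we find

$$
\begin{aligned}
\Big|\frac{d\tilde Q_n}{dt}+\int z\,\partial_y\psi_n\,dy\Big|\le{}&Co_n\int\big(|\partial_y\psi_n|+|\partial_y\omega_n|\big)\mathcal J\,dy+Co_n(1+\|b_y\|_*^2)\\
&+C\int\big(|\partial_t\omega_n|+|\partial_t\omega_{n+1}|\big)\theta\,dx.
\end{aligned}
$$

Sum over $n$. For the first terms use Lemma 3(c). For the second use $o_n\le C\ell_n^{1/2}\|V_y\|_*$. By Lemma 3(d), the third terms add up to at most $C\int_{B_0}p\,\mathcal M(u_y)\,dy\le C\|V_y\|_*$, because $\|p\|_*^2=\int\rho\theta^2dx\le C$. Lemma 3(b) then gives
$$\Big|Z-\int_\tau^t\bar z\,ds\Big|\le C+C\int_\tau^t\|V_y\|_*\big(1+\|\mathcal J\|_*+\|b_y\|_*^2\big)ds. \tag{6.3}$$

By (5.3), the factor in parentheses is in $L^2_{\rm ul}$. Also $\int\theta|V_y|^2dy\in L^1_{\rm ul}$, where for the magnetic part we use $\theta|b_y|^2\le\theta^2+|b_y|^4$. On $\{\theta\le\Lambda\}$ we have $|V_y|^2\le C_\Lambda j^2$. Hence, for every $\Lambda$,
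$$\int_\tau^t\|V_y\|_*^2\,ds\le C_\Lambda+C\Lambda^{-1}(1+t-\tau).$$
For $\Lambda$ large, the right side of (6.3) is therefore at most $C+c_0(t-\tau)$. With (2.4), this proves (6.1).

The upper bound for $v$ follows from (2.2) and $g\le C(1+D)$. For the lower bound, use the first term of (2.2) if $t\le t_1$. Otherwise use the integral over the good times in $[t-t_1,t]$. ∎

## 7. The upper bound for the temperature

The diffusion coefficients are now bounded below, but not yet above. We need a Hölder estimate with explicit dependence on the ellipticity ratio. The exponent below has the same order as in the planar elliptic theorem of Piccinini and Spagnolo [14]. We write $[\cdot]_\gamma$ for the Hölder seminorm in $x$.

**Lemma 9.** *Let $a$ be any continuous coefficient with $a_0\le a\le a_0A$, and put $\gamma=1/(5\sqrt A)$. For $0<h\le1$,*
$$[S(t,t-h)f]_\gamma\le C(a_0)\sqrt A\;h^{-1/4-\gamma/2}\,\|f\|_2 .$$

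*Proof.* By rescaling time and approximating, we may assume that $a_0=1$ and that $a$ is smooth. Let $\epsilon=(8A)^{-1/2}$ and $\langle\xi\rangle=\sqrt{1+\xi^2}$. Define
$$\varphi(x,s)=s^{-\gamma/2}e^{-\Psi(x/\sqrt s)},\qquad \Psi(\xi)=\epsilon\langle\xi\rangle+\epsilon^2\xi^2 .$$
We have $\Psi'^2\le2\epsilon^2+8\epsilon^4\xi^2$ and $\Psi''=\epsilon\langle\xi\rangle^{-3}+2\epsilon^2$. So for every $a\in[1,A]$,
$$\frac{s(\varphi_s-a\varphi_{xx})}{\varphi}=-\frac\gamma2+\frac{\xi\Psi'}2-a(\Psi'^2-\Psi'')\ge-\frac\gamma2+\epsilon\Big(\frac1{\langle\xi\rangle^3}+\frac{\xi^2}{2\langle\xi\rangle}\Big).$$
The last parenthesis is at least $2^{-3/2}$, so the right side is positive.

Let $f(s)$ denote the solution. Its derivative satisfies $|f_x|_s\le(a|f_x|)_{xx}$ in distributions. Therefore
$$s\mapsto\int_{\mathbb R}\varphi(x-x_0,\,r^2+t-s)\,|f_x(x,s)|\,dx$$
is nonincreasing.

By the energy inequality, there is $s\in(t-h,t)$ with $\|f_x(s)\|_2\le h^{-1/2}\|f\|_2$. Since $\varphi(x,s')\le (s')^{-\gamma/2}e^{-x^2/(8As')}$, the periodization of $\varphi(\cdot,s')$ has $L^2$ norm at most $C\sqrt A\,(s')^{1/4-\gamma/2}$ for bounded $s'$. Thus, for $r^2\le h$,
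$$r^{-\gamma}\int_{|x-x_0|\le r}|f_x(x,t)|\,dx\le C\sqrt A\,h^{-1/4-\gamma/2}\|f\|_2.$$
For $r^2>h$, use $\|f(t)\|_\infty\le Ch^{-1/4}\|f\|_2$, which follows from Lemma 6. ∎

**Proposition 10.** *We have $\theta\le C$. The functions $V(\cdot,t)$, $t<T$, have a common modulus of continuity.*

*Proof.* Let $\tau_0=\min\{1,T/4\}$. Both claims hold on $[0,2\tau_0]$. Fix $T'\in(2\tau_0,T)$ and put $\Theta=1+\max_{t\le T'}\|\theta\|_\infty$. On $[0,T']$, the coefficient $a$ and the diagonal entries of $\mathsf A$ lie in $[a_0,a_0A]$, with $A=C\Theta^\alpha$. Let $\gamma=1/(5\sqrt A)$. The constants below, including $a_0$, do not depend on $T'$.

**Step 1: Hölder continuity of $\mathbf u$.** We have $\|\mathbf F\|_2\le C$. In Duhamel's formula for (5.2) on $[t-\tau_0,t]$, split the forcing into the time intervals $[t-2h,t-h]$, where $h=2^{-i}\tau_0$ and $i\ge1$. By the energy inequality, each piece produces a function of $L^2$ norm at most $C\sqrt h$ at time $t-h$. Lemma 9 gives
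$$[\mathbf u(t)]_\gamma\le C\sqrt A\,\Big(1+\sum_hh^{1/4-\gamma/2}\Big)\le C\sqrt A\qquad(\tau_0\le t\le T'). \tag{7.1}$$

**Step 2: the viscous heating.** Let $2\tau_0\le t\le T'$ and $2h\le\tau_0$. Let $G$ be an adjoint density for $a$ ending at $t$. We have
$$\frac d{ds}\int G\ln G\,dx=\int \frac{aG_x^2}G\,dx,\qquad -\ln2\le\int G\ln G\,dx\le\ln\|G\|_\infty.$$
This entropy argument, also due to Nash, gives
$$\int_{t-2h}^{t-h}\!\!\int\frac{aG_x^2}{G}\,dx\,ds\le C+\ln\frac1h .$$

Choose functions $\zeta_i(x)$, with supports of diameter at most $C\sqrt h$, such that $\sum\zeta_i^2=1$ and $\sum|\zeta_i'|^2\le C/h$. Let $\mathbf d_i$ be $\mathbf u$ minus its average with respect to $G\zeta_i^2dx$. By (7.1), $|\mathbf d_i|^2\le CAh^\gamma$ on the support of $\zeta_i$. The derivative of the average drops out of the identity
$$\frac12\frac d{ds}\int G\zeta_i^2|\mathbf d_i|^2=-\int(G\zeta_i^2\mathbf d_i)_x\cdot(\mathsf A\mathbf u_x+\mathbf F)+\frac12\int aG_x\big(\zeta_i^2|\mathbf d_i|^2\big)_x .$$
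Sum over $i$, integrate over $[t-2h,t-h]$, and apply Young's inequality:
$$\iint Ga|\mathbf u_x|^2\le CAh^\gamma\Big(1+\iint\frac{aG}h+\iint\frac{aG_x^2}G\Big)+C\iint G|\mathbf F|^2 .$$
The last term is at most $C\sqrt h$. So the right side is at most $CA^2h^\gamma(1+\ln\frac1h)\le CA^2\gamma^{-1}h^{\gamma/2}$.

**Step 3: conclusion.** The temperature satisfies
$$|\theta_t-(a\theta_x)_x|\le C\big(a|\mathbf u_x|^2+\theta^2+|b_x|^2\big).$$
Test this with $G$ on $[t-\delta,t]$, where $\delta\le\tau_0$. By Proposition 7 and $G(s)\le C(t-s)^{-1/2}$, the last two terms contribute at most $C\delta^{1/10}$. For the first term, sum Step 2 over $h=2^{-i}\delta$, $i\geq1$. Since $\gamma^{-2}=25A$, we obtain
$$\|\theta(t)-S(t,t-\delta)\theta(t-\delta)\|_\infty\le CA^3\delta^{\gamma/2}. \tag{7.2}$$

By Jensen's inequality and the exponential moment, $e^{cS\theta}\le Se^{c\theta}\le C\delta^{-1/2}$. Hence
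$$\Theta\le C+C\ln\frac1\delta+CA^3\delta^{\gamma/2}.$$
Take $\delta=\tau_0A^{-6/\gamma}$. This yields
$$\Theta\le C+C\sqrt A\ln A\le C\Theta^{\alpha/2}(1+\ln\Theta).$$
Since $\alpha<2$, the quantity $\Theta$ is bounded independently of $T'$.

We can now fix $A$ and $\gamma$. Then (7.1) gives a modulus of continuity for $\mathbf u$. Lemma 9 and (7.2) give
$$|\theta(x,t)-\theta(x',t)|\le C\delta^{\gamma/2}+C\delta^{-1/2}|x-x'|^\gamma\qquad\text{for all }\delta\le\tau_0,$$
which is a modulus for $\theta$. Finally, $\varsigma w-ub$ is bounded, so Duhamel's formula for (5.5) gives $[b]_{1/2}\le C$. ∎

## 8. Proof of Theorem 1

We now know that $c\le v,\theta\le C$ and $|V|\le C$ on $[0,T)$.

### Decay in $L^2$

Put $\bar p=\bar\theta/\bar v$ and $\mathsf h(s)=s-1-\ln s$. Define
$$\mathcal H=\int\Big(\tfrac12|\mathbf u|^2+\tfrac12v|b|^2+\bar\theta\,\mathsf h(v/\bar v)+c_v\bar\theta\,\mathsf h(\theta/\bar\theta)\Big)dx.$$
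Then $\mathcal H'=-\bar\theta D$. Moreover, $\mathcal H$ is comparable to $\|(v-\bar v,\mathbf u,b,\theta-\bar\theta)\|_2^2$, and $D$ is comparable to $\|V_x\|_2^2$. Poincaré's inequality and conservation of energy give $\|(\mathbf u,b,\theta-\bar\theta)\|_2^2\le CD$.

Let $\mathcal I=\int u\,(y-\bar vx)\,dx$, so that $|\mathcal I|\le C\mathcal H$. Since
$$\sigma+\bar p=\mu u_y-\frac{\theta-\bar\theta}{v}+\frac{\bar p\,(v-\bar v)}{v},$$
we have
$$\mathcal I'=\int u^2dx-\int\big(\sigma+\bar p-\tfrac12|b|^2\big)(v-\bar v)\,dx\le CD-c\|v-\bar v\|_2^2.$$
For small $\varepsilon$, it follows that $(\mathcal H+\varepsilon\mathcal I)'\le-c(\mathcal H+D)$. So there is $c_1>0$ with
$$\sup_{t<T}e^{c_1t}\mathcal H+\int_0^Te^{c_1t}(\mathcal H+D)\,dt\le C. \tag{8.1}$$

### Decay of $V_x$

Each scalar component $f$ of $V$ solves an equation
$$m_ff_t=(J_f)_x+r_f,\qquad J_f=a_ff_x-P_f .$$
Here $m_f\in\{1,v,c_v\}$, $\ a_f\in\{\mu\rho,\lambda\rho,\nu\rho,\kappa\rho\}$ and $|r_f|\le C(|V_x|+|V_x|^2)$. We take $P_u=p-\bar p$, and $P_f=0$ for the other components.

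Let $J=(J_f)_f$ and $\Omega=|J|+|p-\bar p|$. Then
$$|V_x|\le C\Omega,\qquad |\partial_ta_f|+|\partial_tP_f|\le C\big(|J_x|+\Omega+\Omega^2\big),\qquad \|\Omega\|_2^2\le C(\mathcal H+D).$$
For $\mathcal X=\sum_f\int J_f^2/a_f\,dx$ we have
$$\mathcal X'=\sum_f\int\Big(-2(J_f)_xf_t+\frac{2J_f\,(f_x\partial_ta_f-\partial_tP_f)}{a_f}-\frac{J_f^2\,\partial_ta_f}{a_f^2}\Big)dx .$$
This identity holds for strong solutions because, locally in time, both $J_f$ and $J_f/a_f$ lie in $L^2_tH^1_x\cap H^1_tH^{-1}_x$. Young's inequality gives
$$\mathcal X'+c\|J_x\|_2^2\le C\int(\Omega^2+\Omega^4)\,dx\le C\|J\|_4^4+C(\mathcal H+D). \tag{8.2}$$

Given $\varepsilon>0$, Proposition 10 provides a spatial mollification $\tilde f$ of $f$ with $|f-\tilde f|\le\varepsilon$ and $|\tilde f_x|\le C_\varepsilon$, uniformly in time. Then
$$\int\frac{J_f^4}{a_f}\,dx=-3\int J_f^2\,(J_f)_x\,(f-\tilde f)\,dx+\int J_f^3\Big(\tilde f_x-\frac{P_f}{a_f}\Big)dx.$$
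Hence $\|J_f\|_4^2\le C\varepsilon\|(J_f)_x\|_2+C_\varepsilon\|J_f\|_2$.

For small $\varepsilon$ we can therefore absorb the quartic term in (8.2). Using (8.1) and $\mathcal X\le C(\mathcal H+D)$, we obtain
$$\sup_{t<T}e^{c_1t}\mathcal X+\int_0^Te^{c_1t}\big(\|J_x\|_2^2+\|J\|_4^4\big)dt\le C. \tag{8.3}$$
In particular, $\|V_x(t)\|_2^2\le Ce^{-c_1t}$.

### Decay of $v_x$

Differentiating $v_t=zv+g$ gives
$$(v_x)_t=zv_x+(vz_x+g_x),\qquad |vz_x+g_x|\le C\big(|J_x|+\Omega+\Omega^2\big).$$
By (6.1), (8.1) and (8.3),
$$\|v_x(t)\|_2\le Ce^{-c_0t}+C\int_0^te^{-c_0(t-s)}\|vz_x+g_x\|_2\,ds\le Ce^{-ct}.$$

All the estimates of Theorem 1 thus hold on $[0,T)$. The $H^1$ norm stays bounded, and $v,\theta$ stay away from zero. By the local theory, $T=\infty$. ∎
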